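# On the linear arboricity of graphs of large even degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** The *linear arboricity* of a graph is the least number of linear forests (unions of vertex-disjoint paths) into which its edges can be partitioned. The linear arboricity conjecture bounds this number by $\lceil(\Delta+1)/2\rceil$, where $\Delta$ is the maximum degree. So far it was known for only finitely many values of $\Delta$. We prove it for all sufficiently large even $\Delta$. For large odd $\Delta$ our bound exceeds the conjectured one by one.

## 1 Introduction

All graphs are finite and simple. A *linear forest* is a graph whose components are paths, so a spanning linear forest is the same thing as a path partition. The *linear arboricity* $la(G)$, introduced by Harary [Har70], is the least number of linear forests that partition the edges of $G$.

A $\Delta$-regular graph on $n$ vertices has $n\Delta/2$ edges, while a linear forest has fewer than $n$. Such a graph therefore needs more than $\Delta/2$ linear forests. Akiyama, Exoo and Harary [AEH80] conjectured that this count gives the right answer.

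**Conjecture 1 (linear arboricity conjecture).** *Every graph $G$ of maximum degree $\Delta$ satisfies $la(G)\le\lceil(\Delta+1)/2\rceil$.*

Feige and Fuchs [FF19], in their work on the path partition conjecture of Magnant and Martin [MM09], point out that Conjecture 1 underlies the study of path partitions in regular graphs. By averaging, it gives a partition into at most $n/(\Delta+1)$ paths for odd $\Delta$, and at most $2n/(\Delta+2)$ paths for even $\Delta$. The conjecture is much stronger than these consequences, because it allows every single vertex to be the end of a path only once or twice in the whole decomposition.

### 1.1 Related work

Conjecture 1 is known for $\Delta\le 6$, $\Delta=8$ and $\Delta=10$ [AEH80, AEH81, EP84, Gul86]. It is also known for some classes of graphs, among them graphs of even degree and large girth [Alo88, Mis25] and large regular graphs of degree at least $n/2$ [GKO16]. For random graphs see [DK26].

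For general graphs, Alon [Alo88] proved that $la(G)\le\Delta/2+o(\Delta)$. The error term was reduced in [AS16] and [FFJ20], and then to $O(\sqrt\Delta\log^4\Delta)$ by Lang and Postle [LP23]. Christoph, Draganić, Girão, Hurley, Michel and Müyesser [CDG+25] proved that $la(G)\le\Delta/2+O(\log n)$, and that every $\Delta$-regular graph has a partition into at most $2n/(\Delta+1)$ paths.

We use several earlier ideas. Breaking long cycles by a transversal, and forcing long cycles by labels modulo $q$, come from Alon's approach [Alo88, AS16]. Repeatedly removing random linear forests with few ends is the strategy of [CDG+25], and rotations are due to Pósa [Pós76]. Random matchings with prescribed marginals were brought to edge colouring by Kahn [Kah00], and were combined with resampling by Iliopoulos and Sinclair [IS20]. Our resampling argument adapts that of Moser and Tardos [MT10], in the layered form of [KS11, HV15].

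### 1.2 Our contribution

Our main result is Conjecture 1 for all large even degrees, with no assumption on the order or the structure of the graph.

**Theorem 1.** *There is $d_0$ such that for every $d\ge d_0$, every graph $G$ of maximum degree at most $2d$ satisfies $la(G)\le d+1$.*

The bound is attained by every $2d$-regular graph. Taking $d=\max(d_0,\lceil\Delta/2\rceil)$ gives the following.

**Theorem 2.** *Every graph of sufficiently large odd maximum degree $\Delta$ satisfies $la(G)\le(\Delta+3)/2$. Every graph satisfies $la(G)\le\Delta/2+C$, where $C$ is an absolute constant.*

We do not prove the exact conjecture for odd $\Delta$, and we do not estimate $d_0$.

## 2 Proof overview

A *layer* is a subgraph of maximum degree at most two. By Petersen's theorem, a graph of maximum degree at most $2d$ splits into $d$ layers. We would like to take one edge from every cycle of every layer, so that these edges form the last linear forest. This is possible when the cycles are about as long as Hamilton cycles of $K_{2d+1}$.

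We remove layers in batches of polylogarithmic size. Each layer starts as a random collection of directed paths and cycles in which a vertex is very unlikely to be an end. Three issues need to be handled.

1. *Short cycles.* We separate the arcs into dense and sparse ones. Short cycles with many sparse arcs are so rare that we can cut them open. The others are merged by exchanges along 4-cycles. Merging stops only when a cycle has absorbed a set that few edges leave, and such sets are large.

2. *Ends.* The end of a path loses too little degree. A rotation repairs this, at the price of moving one edge to the last forest. We arrange that all these edges form a sparse matching.

3. *No union bound.* The number of vertices is not bounded in terms of $d$, and our random layers have long-range correlations. We prove a local lemma that resamples along alternating paths.

The batches stop at a large constant degree. The remaining edges are absorbed by a subgraph of large girth that is set aside at the start.

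We write $N(z)$ for the neighbourhood of $z$ and $e_G(T)$ for the number of edges inside $T$. The *codegree* of two distinct vertices is their number of common neighbours. Besides standard concentration inequalities we use three facts.

**Fact 1 (local lemma).** *Consider finitely many events, where each event $A$ depends on $|A|$ variables from a family of independent random variables. Suppose that for some $0<x\le1$ and every variable, the sum of $\Pr(A)e^{x|A|}$ over the events that depend on it is at most $x/2$. Then with positive probability no event occurs.*

This is the general local lemma [AS16] with weights $\Pr(A)e^{x|A|}$. It applies in particular when the probabilities are superpolynomially small in some parameter, and all numbers of incidences between one event or variable and the others are polynomial in it.

**Fact 2 (Hall; Mendelsohn and Dulmage [MD58]).** *Let some vertices of a bipartite graph be called optional. Suppose that for each side there are nonnegative edge weights and $t>0$ such that every non-optional vertex of that side has total weight at least $t$, and every vertex of the other side receives weight at most $t$ from non-optional vertices. Then some matching covers all non-optional vertices.*

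**Fact 3 (a special case of Delcourt and Postle [DP22, Theorem 1.11]).** *Fix $\delta>0$ and let $D$ be large. Consider a 3-uniform hypergraph in which every edge has exactly one vertex in a set $A$, and any two vertices lie in at most two edges. If the degrees in $A$ are at least $(1+\delta)D$ and all other degrees are at most $D$, then some matching covers $A$.*

### 2.1 Proof of Theorem 1

We state three key lemmas, whose proofs are deferred. A nonempty set $T$ is *$r$-tight* in $G$ if $e_G(T)\ge0.999\,r|T|$. Let $B=B(r)$ be the power of two with $\log^{100}r\le B<2\log^{100}r$.

**Lemma 1.** *Fix $0<\eta<1$ and let $r$ be large. Let $G$ have maximum degree at most $2r$, and suppose that every vertex has at most $(1-\eta)2r$ neighbours outside a set $Y$. Then $G$ contains layers $F_1,\dots,F_B$ and a matching $J$ with $V(J)\subseteq Y$, all edge-disjoint, such that the graph $G'$ of remaining edges and the set $Y'=Y\setminus V(J)$ satisfy the following.*

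*(a) $G'$ has maximum degree at most $2(r-B)$.*

*(b) $|N_{G'}(v)\setminus Y'|\le(1-B/r)|N_G(v)\setminus Y|+B/\log^5r$ for every $v$.*

*(c) A pair of codegree $k$ in $G$ has codegree at most $(1-2B/r)k+B/\log^5r$ in $G'$.*

*(d) Every cycle of every $F_c$ has length at least $r\log^2r$, or its vertex set contains a set that is $r$-tight in $G$.*

**Lemma 2.** *Given $0<\eta<1/100$, $\varepsilon>0$ and a positive integer $r_0$, there is $m$ such that the following holds for large $d$. Every $2d$-regular graph $G$ has a subgraph $R$, a matching $J_1$ edge-disjoint from $R$, and vertex sets $Y\subseteq Z$ with $V(J_1)\subseteq Z\setminus Y$, such that:*

*(a) $G-R-J_1$ has maximum degree at most $2(d-m)$.*

*(b) Every vertex has at least $3\eta d$ neighbours in $Y$ and at most $40\eta d$ neighbours in $Z$.*

*(c) If $r\le r_0$ and $H\subseteq G-R-J_1$ has maximum degree at most $2r$, then $H\cup R$ splits into $m+r$ layers whose cycles satisfy $\sum_{C\ni v}1/|C|\le\varepsilon$ for every $v$.*

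**Lemma 3.** *There is an absolute constant $0<\varepsilon<1$ such that the following holds for large $d$. In a graph of maximum degree at most $2d$, let $J$ be a matching and let $\mathcal A,\mathcal B$ be families of cycles, with the matching and all the cycles edge-disjoint. Suppose that every cycle of $\mathcal A$ has at least $2.1d$ edges, or at least $1.8d$ edges that avoid $V(J)$. Suppose also that $\sum_{C\in\mathcal B,\,C\ni v}1/|C|\le3\varepsilon$ for every $v$. Then one can choose an edge from every cycle so that the chosen edges and $J$ form a linear forest.*

*Proof of Theorem 1.* We may assume that $G$ is $2d$-regular. Take $\varepsilon$ from Lemma 3 and put $\eta=\varepsilon/10^4$. Choose $r_0$ so large that Lemma 1 holds with $\eta/2$ for all $r\ge r_0$, and that $\sum_{k>r_0/2}1/(k\log^2k)\le\eta/2$. Apply Lemma 2 and put $r_1=d-m$.

Starting with $G-R-J_1$ and $r=r_1$, apply Lemma 1 repeatedly, passing each time to $G'$, $Y'$ and $r-B$, until $r<r_0$. The sum of $B/(r\log^2r)$ over these batches is at most $\eta/2$. The number of neighbours of a vertex outside $Y$, divided by $2r$, starts at no more than $1-\eta$. By Lemma 1(b) it grows by at most $B/(r\log^2 r)$ in a batch, so the hypothesis of Lemma 1 persists.

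Finish with Lemma 2(c). We have split $G$ into $d$ layers and a matching $J$ with $V(J)\subseteq Z$, namely the union of $J_1$ and the matchings from all batches.

By Lemma 1(c) and induction, the codegrees at the start of a batch are at most $k=2r^2/r_1+r/\log^3r$. Let $T$ be $r$-tight at this time. Counting paths with two edges inside $T$ and using convexity gives $3.99r^2|T|\le k|T|^2$, so
$$\frac1{|T|}\le\frac1{1.995\,r_1}+\frac1{r\log^2r}.\tag{1}$$
By Lemma 1(d), the same bound holds for $1/|C|$ for every cycle $C$ of the batch.

Let $\mathcal A$ consist of the cycles from batches with $r\ge\varepsilon d$, and let $\mathcal B$ consist of all other cycles. By (1), the sum of $1/|C|$ over the cycles of $\mathcal B$ through a vertex is at most $\varepsilon d/(1.995r_1)+\eta/2+\varepsilon\le3\varepsilon$.

Now let $C\in\mathcal A$ have fewer than $2.1d$ edges. It contains an $r$-tight set $T$, and $|T|\ge1.99d$ by (1). Every vertex has at most $40\eta d\le0.004r$ neighbours in $Z$. Summing degrees inside $T$ gives
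$$1.998\,r|T|\le2r|T\setminus Z|+0.004\,r|T|.$$
Hence $C$ has at least $1.98d$ vertices outside $Z$ and at most $0.12d$ in $Z$, so at least $1.8d$ of its edges avoid $V(J)$.

Lemma 3 now gives one linear forest, and removing its edges turns the $d$ layers into linear forests. ∎

## 3 Proofs of Lemma 2 and Lemma 3

### 3.1 Proof of Lemma 2

Fix an integer $q\ge\max(3,4r_0/\varepsilon)$, and let $m$ be large. Put $l=4r_0\lfloor\eta m/r_0\rfloor$. Take a $(2m-l)$-regular graph on $2m-1$ *high* vertices, and add $l$ *low* vertices joined to all the high ones. High vertices now have degree $2m$, and low vertices have degree $2m-1$. Divide the low vertices into $4r_0$ equal groups.

Every finite graph has finite covering graphs of arbitrarily large girth. Let $K$ be a cover of our graph with girth at least $2m/\varepsilon$. Its vertices inherit their types and groups.

**The construction.** Put $\zeta=\eta/(2m)$. Map the vertices of $G$ independently to $V(K)$, where all high images are equally likely and each low image is $1-\zeta^2$ times as likely as a high one. Let $V_i$ be the preimage of $i$. Vertices of $G$ inherit types and groups from their images.

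Each high vertex, say in $V_i$, receives at most one of the following roles. For each edge $ij$ of $K$ it is *optional for $ij$* with probability $\zeta$. It joins $Y$ with probability $2\eta$, and a set $Y_1$ with probability $10\eta$. By Fact 1, we may assume that in every neighbourhood each combination of image and role occurs $1+o(1)$ times its expected number of times.

Let $O$ be the set of low or optional vertices, and let $Z=O\cup Y\cup Y_1$. A vertex is low with probability at most $2\eta$ and optional with probability at most $\eta$, so (b) holds. By Hall's theorem there is a matching $J_1$ from $O$ into $Y_1$ that covers $O$.

For each edge $ij$ of $K$, apply Fact 2 with unit weights to the edges of $G-J_1$ between $V_i$ and $V_j$. Its hypothesis holds because $1-\zeta<1-\zeta^2<1$ and no two low vertices of $K$ are adjacent. We get a matching that misses only vertices optional for $ij$. Let $R$ be the union of these matchings.

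In $R$, low vertices have degree $2m-1$, optional vertices have degree $2m-1$ or $2m$, and all others have degree $2m$. Since $J_1$ covers $O$, (a) follows. The map from $R$ to $K$ is injective on neighbourhoods, so $R$ has girth at least $2m/\varepsilon$.

**Absorbing $H$.** Split $H$ into $r$ layers and direct their paths and cycles. We turn each of them, in turn, into a red layer and a blue layer.

Complete the directed layer to a permutation of $V(G)$ by dummy arcs. Divide each cycle of length at least two into runs of two or three arcs, and give each run a uniformly random non-constant red-blue colouring. Colour loops at random. The genuine red arcs then partition $V(G)$ into paths with at most four arcs. Give these paths independent uniform labels in $\mathbb Z_q$. Call a vertex an *open tail* if its outgoing arc is blue, and an *open head* if its incoming arc is blue.

For $a\in\mathbb Z_q$, consider the unused edges of $R$ between open tails with label $a$ and open heads with label $a+1$. Choose two groups of low vertices that have not been chosen before. Tails in the first group and heads in the second are now the optional vertices.

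Each vertex loses at most $2r_0$ edges of $R$ in the whole process. By Fact 1, we may assume that the open tails with a given label form a fraction $(1+o(1))/(2q)$ of every remaining $R$-neighbourhood, as $m\to\infty$. We may assume the same for open heads, and within each group in the neighbourhood of a high vertex.

Put $\xi=\eta/(3r_0)$. Give weight $1-\xi$ to edges at low heads and weight $1$ to the others. Every tail has weight at least $(1-2\eta\xi-o(1))m/q$. Every head receives at most $(1-\xi+o(1))m/q$ from non-optional tails, since each group holds at least a fraction $\xi$ of the neighbours of a high vertex. The symmetric statement holds for heads, so Fact 2 applies.

Add the resulting matchings, for all $a$, to the genuine red arcs. This gives a layer whose cycles have length at least $q$. Treat the blue arcs in the same way, with the colours exchanged.

In each red-blue pair, every vertex is once an open tail and once an open head. So high vertices lose $2r$ edges of $R$ in total, and low vertices lose at least $2r-1$. The rest of $R$ splits into $m-r$ layers. At each vertex the sum of $1/|C|$ is at most $2r/q+m\cdot\varepsilon/(2m)\le\varepsilon$. ∎

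### 3.2 Proof of Lemma 3

A *node* is an edge of $J$ or a vertex not covered by $J$. Each node has two *slots*, located at the two ends of the edge, or both at the vertex. Give each node a uniform label in $\{0,\dots,101\}$. Make a random one of its slots the in-slot, and the other the out-slot.

For $C\in\mathcal A$ with at least $2.1d$ edges, list $\lceil2.1d\rceil$ of them and keep each with probability $6/7$. For any other $C\in\mathcal A$, keep $\lceil1.8d\rceil$ edges that avoid $V(J)$. Each kept edge picks a random slot at each of its ends. It is *eligible* if it joins an out-slot with label $a$ to an in-slot with label $a+1$, where $1\le a\le100$.

A kept edge is eligible with probability $p=50/102^2$. Given the label and direction of one of its slots, this probability is at most $1.02p$. So the expected number of eligible edges is at least $1.8dp$ on a cycle. At a slot, given the choices made at its node, it is at most $2d\cdot\frac67\cdot1.02p<1.75dp$. The corresponding bounds $1.79dp$ and $1.76dp$ each fail with probability $e^{-\Omega(d)}$.

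A cycle $C\in\mathcal B$ has fewer than $|C|/30000$ edges between nodes with label $0$ with probability $e^{-\Omega(|C|)}$. Fact 1 avoids all these failures, if $x$ is a small absolute constant and $\varepsilon$ is small in terms of $x$.

Apply Fact 3 to the triples formed by a cycle of $\mathcal A$ and the two slots of one of its eligible edges. We get one edge from each cycle of $\mathcal A$, with no slot used twice. Labels increase along these edges, so together with $J$ they form a linear forest.

Finally, let each $C\in\mathcal B$ choose a uniform edge between nodes with label $0$. The expected number of other choices that share a node with it is $O(\varepsilon)$. By Fact 1 with $x=1$, the choices can be made node-disjoint. Adding them leaves a linear forest. ∎

## 4 Proof of Lemma 1

We may assume that $G$ is $2r$-regular. Otherwise, repeatedly take two copies of the graph and join the two copies of each vertex of deficient degree. Put all new vertices in $Y$. The original graph is an induced subgraph, and each new vertex has at most one neighbour in it. So the hypothesis holds for the new graph, and the conclusions restrict to the original one.

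From now on, distances and $N(z)$ refer to $G$. We use the parameters
$$s=\lfloor r/B\rfloor,\quad L=r\log^2r,\quad h=\log^2r,\quad b=\frac B{\log^{10}r},\quad\rho=\frac1{r\log^{20}r},\quad\kappa=s^{-10^{-5}}.$$
We write $\mathrm{polylog}$ for a factor bounded by a fixed power of $\log r$. We let $\Lambda$ be a fixed power of $\log r$ that is large enough for Section 5. A quantity is *negligible* if it is $r^{-\omega(1)}$.

### 4.1 Typical matchings

Lemmas 4, 5 and 6 below are proved in Section 5.

**Lemma 4.** *$G$ has edge-disjoint spanning oriented subgraphs $D_1,\dots,D_B$, with all in- and out-degrees equal to $s$, such that for every $c$:*

*(a) every vertex has at least $\eta s/2$ in-neighbours and at least $\eta s/2$ out-neighbours in $Y$;*

*(b) $e_{D_c}(T)\le e_G(T)/B+2r^{2/3}|T|$ whenever $|T|\le L$.*

We call the index $c$ a *colour*. Two arcs $uw$ and $u'w'$ of $D_c$, with $u\ne u'$ and $w\ne w'$, are *partners* if $uw'$ and $u'w$ are also arcs of $D_c$.

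**Lemma 5.** *The arcs of $D_c$ can be partitioned into sets called cells and a set of sparse arcs, so that:*

*(a) At most $\kappa^{33}s^2$ sparse arcs go from one set of at most $s$ vertices to another (the sets may intersect).*

*(b) Every cell $K$ has at least $s^{1.996}$ arcs, and their tails lie in the in-neighbourhood of a single vertex.*

*(c) Every $e\in K$ has at least $s^{1.993}$ partners in $K$. Moreover, $K$ has an ordering that starts with $e$, in which every other arc is a partner of $e$ or has at least $s^{1.993}$ earlier partners.*

Fix such an ordering for every $e$. A *$j$-path* is a directed path with $j$ arcs. For a family $\Phi$ of $j$-paths, put $\mu(\Phi)=|\Phi|/s^j$. The following families of 1-paths and 2-paths in $D_c$ are called *tests*.

- **(T1)** For a cell $K$ and $e,f\in K$: the set $K$, the partners of $e$ in $K$, and the partners of $f$ that precede $f$ in the ordering for $e$.

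- **(T2)** For a cell $K$, let the weight of a cell $K'$ be the number of 2-paths with first arc in $K$ and second arc in $K'$. Each cell of weight at least $s^{2.96}$ forms a *group* by itself. Divide the other cells into groups of weight less than $2s^{2.96}$, all but at most one of weight at least $s^{2.96}$. The 2-paths from $K$ into a given group form a test. So do the 2-paths with first arc in $K$ and second arc sparse.

- **(T3)** For a vertex $v$, consider the arcs whose tails are out-neighbours of $v$. If at least $s^{1.98}$ of them lie in some cell, then those in that cell form a test. The remaining ones form one more test. We call these tests the *pieces* of $v$.

- **(T4)** For a vertex $v$: the sparse arcs whose tail is an in-neighbour of $v$ and has at most $2\kappa^2s$ outgoing sparse arcs. The same definition with all directions reversed gives another test.

Each nonempty test lies within distance 3 of a vertex, its *centre*. Each vertex is the centre of $r^{O(1)}$ such tests.

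**Matchings and bad cycles.** In each colour, a vertex has a *tail site* and a *head site*. An arc $uw$ joins the tail site of $u$ to the head site of $w$, so $D_c$ becomes an $s$-regular bipartite graph. A matching $M_c$ of this graph is a disjoint union of directed paths and cycles of $D_c$. Unmatched sites are *holes*. The tail sites of $N(z)$ in one colour form a *window at $z$*, and so do the head sites. A window with more than $h$ holes is *crowded*.

A cycle is *tiny* if its length is less than $s^{0.9}$. On a directed cycle $C$ of $D_c$ with $|C|<L$ we *mark* arcs as follows.

1. If $|C|=3$ and all three arcs are sparse, mark all of them.

2. If $4\le|C|\le s/4$, mark $v_0v_1$ whenever $v_0v_1v_2v_3$ is a subpath and $v_2v_3$ is sparse.

3. If $|C|>s/4$, mark each sparse arc $uw$ of $C$ that meets two conditions. First, at most $\kappa^{16}s$ sparse arcs go from $u$ to $V(C)$, and at most $\kappa^{16}s$ go from $V(C)$ to $w$. Second, $u$ has at least $\kappa^2s$ out-neighbours off $C$, and $w$ has at least $\kappa^2s$ in-neighbours off $C$.

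Such a cycle is *bad* if it has at least $\kappa|C|/2$ marked arcs. We will delete one random marked arc from every bad cycle of $M_c$. Let $a_c(u)$ be the expected number of holes among the two sites of $u$ after this deletion, for the given $M_c$. For a set $A$ write $a_c(A)=\sum_{u\in A}a_c(u)$.

**Possible rotations.** Let $\Phi_{c,u}$ be the family of 2-paths of $D_c$ that lie inside $Y$ and have their middle vertex in $N(u)$. By Lemma 4(a),
$$|\Phi_{c,u}|\ge\eta^3rs^2/2.\tag{2}$$
Let $\pi_{c,u}(z)$ be the fraction of these paths that meet $N(z)$. A vertex set $X$ *traps* $(c,u)$ if at least half of the paths of $\Phi_{c,u}$ avoid $\bigcup_{z\in X}N(z)$, but $M_c$ contains fewer than $s^{0.95}$ of the paths that do so.

We call $(M_1,\dots,M_B)$ *typical* if it has the following properties.

- **(A1)** No window is crowded. For all $c$ and $z$, we have $a_c(N(z))\le6h$, and at most $s^{0.91}$ vertices of $N(z)$ lie on tiny cycles of $M_c$.

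- **(A2)** For every test $\Phi$ of $D_c$, the matching $M_c$ contains at most $\Lambda\mu(\Phi)+h$ members of $\Phi$. If $\mu(\Phi)\ge\sqrt s$, it contains at least $\mu(\Phi)/\Lambda$ of them.

- **(A3)** Let $\mathcal E$ be a multiset of pairs $(c,u)$ with multiplicities at most two, such that for every $z$ at most $B$ members have $u\in N(z)$. Then every set $X$ traps at most $|X|$ members of $\mathcal E$.

- **(A4)** For every $z$, both $\sum_ca_c(N(z))$ and $\sum_{c,u}a_c(u)\pi_{c,u}(z)$ are at most $b/2$. Also, $z$ lies on a tiny cycle in at most $b$ colours.

- **(A5)** The graph $G-\bigcup_cM_c$ and the set $Y$ satisfy the inequalities of Lemma 1(b) and (c), with error $b$ in place of $B/\log^5r$.

**Lemma 6.** *A typical sequence of matchings exists.*

### 4.2 Constructing the layers

Fix a typical sequence. We start from $F_c=M_c$, regarded as an undirected graph, and modify it in four steps.

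**Step 1: cutting bad cycles.** Delete an independent uniform marked arc from every bad cycle. An *end* is a pair $(c,u)$, counted with multiplicity $2-\deg_{F_c}(u)$. By (A4), Chernoff's bound and Fact 1, we can arrange that for every $z$,
$$\#\{\text{ends }(c,u):u\in N(z)\}\le b,\qquad\sum_{\text{ends }e}\pi_e(z)\le b.\tag{3}$$

**Step 2: choosing a 2-path for every end.** The *candidates* of an end $e=(c,u)$ are the members of $\Phi_{c,u}$ contained in $M_c$. There are at most $2r$ of them. By (A3) with $X=\emptyset$, there are at least $k_0=\lceil s^{0.95}\rceil$.

We claim that every end has a probability distribution on its candidates, with all probabilities at most $1/k_0$, such that for every $z$,
$$\sum_{\text{ends }e}\Pr(\text{the candidate of }e\text{ meets }N(z))\le11b\log^2r.\tag{4}$$
Take any weights $\psi_z\ge0$. Let the cost of a path be the sum of $\psi_z$ over those $z$ whose neighbourhood it meets. Let $t(e)$ be the $k_0$-th smallest cost of a candidate of $e$. By the minimax theorem, it suffices to show that $\sum_et(e)\le11b\log^2r\sum_z\psi_z$.

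Let $w(e)$ be the average cost over $\Phi_e$. By (3), $\sum_ew(e)\le b\sum_z\psi_z$. For $\theta>0$, put each $z$ in a set $X$ independently, with probability $q_z=\min(1,\psi_z/\theta)$ if $\psi_z\ge\theta/r$, and $q_z=0$ otherwise. Suppose that
$$10w(e)\le\theta\le t(e)/\log^2r.\tag{5}$$
A 2-path meets at most $6r$ neighbourhoods. So a candidate of cost at least $t(e)$ avoids $\bigcup_{z\in X}N(z)$ with probability at most $e^{6-\log^2r}$. On the other hand, the expected fraction of $\Phi_e$ that meets this union is at most $1/10$. Hence $X$ traps $e$ with probability at least $1/2$.

By (A3), at most $2\sum_zq_z$ ends satisfy (5). Integrating over $\theta$ gives
$$\sum_e\Bigl(\frac{t(e)}{\log^2r}-10w(e)\Bigr)\le2(1+\log r)\sum_z\psi_z,$$
which proves the claim.

Discard each candidate of $(c,u)$ whose middle vertex $p$ is the vertex of an end, or for which the edge $up$ lies in some $M_{c'}$. This removes at most $3B$ candidates, so renormalizing at most doubles the probabilities.

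Now choose the candidates independently. Each vertex lies on at most $3B$ of the 2-paths contained in the matchings, and each such path is a candidate of at most $b$ ends. So the expected number of other choices that meet a given choice is at most $18Bb/k_0$.

Put $t=\lceil b\log^3r\rceil$. For every $z$ and every set of $t$ ends, consider the event that all their choices meet $N(z)$. By (4), the events of this kind that involve a given end have total probability at most $O(r^3)(22b\log^2r)^{t-1}/(t-1)!=o(e^{-t})$.

By Fact 1 with $x=1$, we can choose the candidates to be vertex-disjoint, with at most $b\log^3r$ of them meeting any neighbourhood.

**Step 3: rotations.** Process the ends one at a time. Suppose $(c,u)$ has chosen the path $xpx'$. Add the *pivot edge* $up$ to $F_c$, and move one of $px,px'$ from $F_c$ to $J$. If $p$ was on the same path as $u$, move the edge that leads from $p$ towards $u$.

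This keeps $F_c$ a layer and creates no cycle. The pivot edges are distinct, and at most $b$ of them meet any vertex. The set $J$ is a matching inside $Y$. For each colour $c$, every vertex is now incident with at least two edges that are in $F_c$ or were moved from $F_c$ to $J$. Every cycle of $F_c$ is a cycle of $M_c$ that is not bad.

**Step 4: merging.** Give every vertex an independent uniform *tag* in $\{1,\dots,B\}$. Independently, *star* every arc of every $M_c$ with probability $s^{-1/2}$. A path of $M_c$ is *tagged* if all its vertices have tag $c$. A *port* is a tagged starred arc that lies in a cell.

Consider the following families $\Psi$ of paths of $M_c$:

- the non-sparse arcs of one cycle of length less than $L$;
- the members in $M_c$ of a test of type (T1) or (T2);
- those among the latter that lie on, or those that lie off, a given union of at most $s^{0.11}$ cycles of $M_c$.

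We can arrange the following.

**(P)** *If $|\Psi|\ge s^{0.8}$, then at least $|\Psi|/(10B^3)$ members of $\Psi$ are tagged, and at least $|\Psi|/(10B^3\sqrt s)$ are tagged and end with a starred arc. A cell $K$ has at most $\min(2\sqrt s,\,3\Lambda|K|s^{-3/2})$ ports.*

Indeed, $\Psi$ has at least $|\Psi|/5$ vertex-disjoint members, and $|M_c\cap K|\le\min(s,\Lambda|K|/s+h)$. So each requirement fails with probability at most $\exp(-s^{0.29})$. One test gives at most $\exp(s^{0.12})$ families. We combine these into one event and apply Fact 1.

A tagged arc of $M_c$ is *available* if it is currently in $F_c$ and does not lie on a tiny cycle of $M_c$. A *switch* replaces partners $uw,u'w'\in M_c\cap F_c$ by $uw',u'w$. If $uw$ lies on a cycle of $F_c$ and $u'w'$ lies in another component, the switch merges the two components into a path or a cycle. A switch is *permitted* if neither new edge is a pivot edge. For a given arc, at most $2b$ switches are not permitted. Call a cycle *small* if its length is in $[s^{0.9},L)$.

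*Phase 1.* Repeat the following for as long as possible. Take a small cycle $S$ of $F_c$ and a cell $K$ in which $S$ has an available port. Perform a permitted switch between two available arcs of $K$, exactly one of which is on $S$.

Charge the switch to that port. The component of the port's tail becomes a path or grows by at least $s^{0.9}$ vertices. So at most $2\sqrt s\,L/s^{0.9}\le s^{0.61}$ switches take place in a cell. Together with (A1), Lemma 5(b) and Steps 1 and 2, this shows that throughout Phase 1,
$$\text{at most }2s^{0.91}\text{ tagged arcs of any cell are unavailable.}\tag{6}$$

*Phase 2.* Each tiny cycle of $F_c$ is not bad, so it has an arc $e$ in some cell $K$. Perform a permitted switch between $e$ and an available partner in $K$. Such a partner exists by (6): the arc $e$ has at least $s^{0.99}$ tagged partners in $K$ by (A2) and (P), and this phase makes at most $s^{0.91}$ switches in $K$.

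**Lemma 7.** *The vertex set of every small cycle that remains after Phase 1 contains an $r$-tight set.*

*Proof of Lemma 1.* Switches preserve degrees and keep the layers edge-disjoint, so (a) follows from Step 3.

An edge of $\bigcup_cM_c$ lies in $G'$ only if it was cut or switched out. At each vertex there are $O(b)$ such edges: at most $b$ were cut, at most two are tagged, and at most $2b$ lie on tiny cycles. Each neighbourhood contains at most $2b\log^3r$ vertices of $J$. So (A5) gives (b) and (c).

Every final cycle of length less than $L$ contains the vertices of a small cycle left by Phase 1. Thus Lemma 7 gives (d). ∎

### 4.3 Proof of Lemma 7

We work in one colour, and write $D=D_c$ and $M=M_c$.

**Observation 7.1.** *If a cycle $C$ of $M$ with $4\le|C|<L$ is not bad, then it has at most $\kappa|C|$ sparse arcs.*

*Proof.* This is clear for $|C|\le s/4$. Otherwise $V(C)$ spans at most $\kappa^{32}s|C|$ sparse arcs, by Lemma 5(a). So at most $2\kappa^{16}|C|$ arcs of $C$ violate the first condition for being marked.

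Suppose that a sparse arc $uw$ of $C$ meets the first condition but violates the second at $u$. Then $u$ has at most $2\kappa^2s$ outgoing sparse arcs, and at least $s/2$ out-neighbours on $C$. By (A2) for the tests (T4), each vertex has at most $2\Lambda\kappa^2s+h$ such in-neighbours $u$. Double counting shows that there are at most $5\Lambda\kappa^2|C|$ such arcs. The same holds at $w$. Thus only $o(\kappa|C|)$ sparse arcs are unmarked. ∎

Let $S$ be a small cycle after Phase 1. It was formed from at most $s^{0.11}$ small cycles of $M$, none of them bad. Let $M_S$ be their set of arcs. All but at most $2s^{0.11}$ of these arcs are still on $S$.

Let $\mathcal K$ be the set of cells in which $S$ has an available port. Let $E$ be the union of these cells, and put $k=|E|/s$. By Observation 7.1 and (P), $S$ has at least $|S|/(40B^3\sqrt s)$ available ports, while $E$ has at most $3\Lambda k/\sqrt s$ ports. With Lemma 5(b), this gives
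$$|S|\le120\Lambda B^3k,\qquad|\mathcal K|\,s^{0.996}\le k.\tag{7}$$

**Observation 7.2.** *For every $K\in\mathcal K$, at most $s^{0.92}$ arcs of $M\cap K$ lie outside $M_S$. Moreover, $|\mathcal K|\le s^{0.01}$.*

*Proof.* Let $e\in K$ be an available port on $S$. Ignore the at most $2b$ partners with which $e$ may not be switched. Suppose that some other available arc of $K$ is off $S$, and let $f$ be the first one in the ordering for $e$.

Since Phase 1 has ended, $f$ is not a partner of $e$. So $f$ has at least $s^{0.99}$ earlier tagged partners, by (A2) and (P). By (6), one of these is available, is not ignored, and may be switched with $f$. It lies on $S$ by the choice of $f$, which contradicts the end of Phase 1.

Hence at most $3s^{0.91}$ tagged arcs of $K$ lie outside $M_S$, and (P) gives the first claim. The second follows from $|M\cap K|\ge s^{0.996}/\Lambda$ and $|S|<L$. ∎

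**Observation 7.3.** *Put $\delta=\kappa^{1/2}$. At most $\delta ks^2$ of the 2-paths of $D$ have their first arc in $E$ and their second arc outside $E$.*

*Proof.* Let $K\in\mathcal K$, and let $\Phi$ be one of its tests (T2) with $\mu(\Phi)\ge s^{0.96}$. By (A2) and Observation 7.2, at least $\mu(\Phi)/(2\Lambda)$ members of $\Phi$ lie in $M_S$.

If $\Phi$ belongs to a group, then by (P) more than $2s^{0.11}$ of these members end with a port. So the group contains a cell of $\mathcal K$. Therefore at most $2s^{2.96}(|\mathcal K|+1)\le3s^{2.97}$ of the 2-paths from $K$ enter cells outside $\mathcal K$.

Next consider the tests with a sparse second arc. Since $M_S$ has at most $\kappa|S|$ sparse arcs, the sum of $\mu(\Phi)$ over these tests, for all $K\in\mathcal K$, is at most $2\Lambda\kappa|S|+|\mathcal K|s^{0.96}$. The observation now follows from (7). ∎

Let $\alpha(v)$ and $\beta(v)$ be the fractions of the incoming and the outgoing arcs at $v$ that lie in $E$. Then $\sum\alpha=\sum\beta=k$, and $\sum\alpha(1-\beta)\le\delta k$. Since $\alpha-\beta\le\alpha(1-\beta)$, we get $\sum|\alpha-\beta|\le2\delta k$, and hence $\sum\beta(1-\beta)\le3\delta k$.

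Let $T=\{v:\beta(v)\ge1/2\}$. Both $\alpha$ and $\beta$ are within $8\delta k$ of the indicator of $T$ in $\ell_1$. So $|T|=(1+O(\delta))k$, and only $O(\delta ks)$ arcs of $D$ enter or leave $T$.

It remains to show that $S$ contains almost all of $T$. Let $X$ be the set of vertices of $T$ that are not tails of arcs of $M\cap E$. Let $t(v)$ be the number of arcs outside $E$ whose tail is an out-neighbour of $v$. The previous paragraph gives $\sum_{v\in T}t(v)=O(\delta ks^2)$.

A vertex $v$ has at most $s^{0.02}+1$ pieces. Those that do not come from a cell of $\mathcal K$ have total size at most $t(v)+|\mathcal K|s^{1.98}$. By (A1) and (A2), the number of out-neighbours of $v$ in $X$ is at most
$$\Lambda\bigl(t(v)/s+s^{0.99}\bigr)+h(s^{0.02}+2).$$
Summing over $v\in T$ shows that $o(ks)$ arcs go from $T$ to $X$. Since few arcs enter $T$, it follows that $|X|=o(k)$. By Observation 7.2, at most $|\mathcal K|s^{0.92}=o(k)$ further vertices of $T$ are off $S$.

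Thus $T'=T\cap V(S)$ is nonempty and spans $(1-o(1))s|T'|$ arcs of $D$. By Lemma 4(b), $e_G(T')\ge(1-o(1))r|T'|$. ∎

## 5 Existence of typical matchings

### 5.1 Proofs of Lemma 4 and Lemma 5

*Proof of Lemma 4.* Pair the edges at each vertex so that at most one pair has exactly one edge leading to $Y$. This splits $G$ into closed trails. Orient these trails. All in- and out-degrees are $r$, and every vertex has at least $\eta r-1$ in-neighbours and at least $\eta r-1$ out-neighbours in $Y$.

We halve this digraph $\log_2B$ times, viewing it as a bipartite graph on sites. If the degree is odd, first discard a perfect matching. Take a maximal family of edge-disjoint 4-cycles, and assign the two perfect matchings of each 4-cycle to the two halves at random. The remaining graph has even degrees. Pair its edges as above, and assign the edges of each resulting closed trail alternately. Both halves are regular.

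The remaining graph has no 4-cycle, so it has $O(|T|^{3/2})=o(r^{2/3}|T|)$ arcs inside any set $T$ with $|T|\le L$. By Hoeffding's inequality, the number of arcs inside $T$ in one half exceeds half of the previous number by more than $r^{2/3}|T|$ with probability $\exp(-\Omega(r^{1/3}|T|))$. Likewise, the number of neighbours of a site in $Y$ is halved up to an error of $r^{2/3}$, except with probability $\exp(-\Omega(r^{1/3}))$.

It is enough to consider sets $T$ that are connected in $G$. At most $(2er)^t$ such sets of size $t$ contain a given vertex. So Fact 1 applies with $x=r^{-2}$. The errors from successive halvings form a geometric series, which gives (a) and (b). ∎

*Proof of Lemma 5.* Consider $\alpha s^2$ arcs with at most $s$ tails and at most $s$ heads, where $\alpha\ge s^{-0.01}$. Two applications of the Cauchy–Schwarz inequality show that, on average, one of these arcs has at least $\alpha^3s^2-2s\ge\alpha^3s^2/2$ partners among them.

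Put $\gamma=\kappa^{100}=s^{-0.001}$. As long as some arc has at least $\gamma s^2$ partners that are not yet in cells, we find a new cell among these partners. When this is no longer possible, declare the remaining arcs sparse. The count above then gives (a).

To find the cell, consider the graph of the partner relation on these arcs. It has at most $s^2$ vertices, and it has an induced subgraph of minimum degree at least $\gamma^3s^2/4$. Pass to this subgraph. Define the closure of $e$ by starting with $e$ and its partners, and repeatedly adding any arc with at least $\gamma^7s^2$ partners in the current set. If some closure is not the whole graph, delete it and repeat.

A deletion lowers each remaining degree by less than $\gamma^7s^2$. While the minimum degree is at least $\gamma^3s^2/8$, there can be at most $8\gamma^{-3}$ deletions, and they lower degrees by at most $8\gamma^4s^2$ in total. So the minimum degree never falls below $\gamma^3s^2/8$. The process ends with a nonempty set $K$ that satisfies (b) and (c). ∎

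### 5.2 Properties of a random matching

Consider the bipartite graph on all sites of all colours. Given positive *activities* $\lambda_e$, the *hard-core distribution* picks a matching with probability proportional to the product of its activities.

The constant vector $(1-\rho)/s$ is in the interior of the matching polytope. The distribution of maximum entropy with these marginals is therefore hard-core (see [Kah00]). Fix this distribution. Each arc is present with probability $(1-\rho)/s$, each site is a hole with probability $\rho$, and the colours are independent.

A *query* to a site reveals its mate, or that it is a hole. A *history* is the outcome of a sequence of adaptive queries. Given a history, the rest of the matching is hard-core on the unrevealed sites, with the same activities. A history *avoids* a vertex set $W$ if it reveals no site within distance 10 of $W$. It is *safe* if every window has conditional expected number of holes at most $h/10$.

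The next lemma follows from an identity of Heilmann and Lieb [HL72].

**Lemma 8.** *Consider any hard-core distribution on a bipartite graph, and delete a site $u$. Then the hole probabilities on the side of $u$ do not increase, those on the other side do not decrease, and the absolute values of all these changes sum to at most one. Moreover, if $X$ is the number of holes in a set of sites on one side, then $\mathbb E2^X\le e^{\mathbb EX}$.*

*Proof.* Let $\Xi_A$ be the total weight of the matchings that avoid a set $A$ of sites, and let $\Xi=\Xi_\emptyset$. For a path $P$ with $|P|$ edges, let $\lambda(P)$ be the product of its activities. Superimposing two matchings and considering the alternating path that starts at $u$ gives
$$\Xi_{uv}\Xi-\Xi_u\Xi_v=\sum_{P\text{ from }u\text{ to }v}(-1)^{|P|-1}\lambda(P)\,\Xi_P^2,\qquad\Xi_u\Xi=\sum_{P\text{ from }u}\lambda(P)\,\Xi_P^2,$$
where the last sum includes the trivial path. Dividing the first identity by $\Xi_u\Xi$ gives the change at $v$, and the first assertion follows.

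By induction, sites on one side are all holes with probability at most the product of their hole probabilities $p_v$. Hence $\mathbb E2^X\le\prod(1+p_v)\le e^{\mathbb EX}$. ∎

In particular, given a safe history, each window is crowded with negligible probability.

**Lemma 9.** *Every activity lies between $s/\mathrm{polylog}$ and $s\cdot\mathrm{polylog}$.*

*Proof.* For an arc $e$ between sites $u$ and $w$,
$$(1-\rho)/s=\lambda_e\Pr(u\text{ and }w\text{ are holes}).\tag{8}$$
By Lemma 8, the probability on the right is at least $\rho^2$, which gives the upper bound. Its sum over the neighbours $w$ of $u$ is at most $\rho(s\rho+1)$. So the sum of $1/\lambda_e$ at any site is at most one, and at least half of the arcs there have activity at least $s/2$.

Now fix $e$ and condition on $u$ being a hole. This history is safe. Take a matching in which $w$ is a hole and no window within distance one of $w$ is crowded. There are at least $s/3$ matched neighbours $y$ of $w$ with $\lambda_{yw}\ge s/2$. Replace the arc at such a site $y$ by $yw$. The weight drops by at most a polylogarithmic factor. The result has at most $h+1$ preimages, since the old mate of $y$ is now a hole adjacent to $y$.

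Hence $w$ is a hole with conditional probability at most $\mathrm{polylog}/s$. Now (8) gives the lower bound. ∎

The next two lemmas are proved by similar switching arguments. Both concern a single colour.

**Lemma 10.** *Let $j\le2$, and let $\Phi$ be a family of $j$-paths within distance 3 of a set $W$, with $\mu=\mu(\Phi)\ge\sqrt s$. Condition on a history that avoids $W$. Consider the event that the matching contains at most $\mu/\Lambda$ members of $\Phi$, and that no window at a vertex of a member of $\Phi$ is crowded. This event has probability at most $2^{-B^4(1+\mu/s)}$.*

*Proof.* Put $k=\lceil B^4(1+\mu/s)\rceil$. Given a matching $M$ in the event, choose $P_1,\dots,P_k\in\Phi$ independently and uniformly. Each contains a given vertex with probability at most $3/\mu$.

Let $A_i$ consist of the in- and out-neighbours of the vertices of $P_i$, together with their neighbours along $M$. Then $|A_i|=O(s)$, so the expected number of other chosen paths that meet $A_i$ is at most $\min(k,O(ks/\mu))=O(B^4)$. Call $i$ good if $P_i$ is disjoint from the other paths and at most $B^5$ of them meet $A_i$. Each $i$ is good with probability $1-o(1)$. So with probability at least $1/2$, the set $I$ of good indices has size at least $k/2$.

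Insert the good paths into $M$, deleting the arcs that share a site with them. The resulting matching $M'$ is consistent with the history. Each insertion adds $j$ arcs and deletes at most $2j$, so Lemma 9 gives $\Pr(M)\le(s^j\,\mathrm{polylog})^{|I|}\Pr(M')$.

We count preimages, given $M'$ and $I$. The matching $M'$ contains at most $\mu/\Lambda+4k\le2\mu/\Lambda$ members of $\Phi$, and each inserted path is one of these. The old mate of a site of an inserted path, if it had one, is an adjacent site that is now a hole or lies on an inserted path. By goodness there are $O(h+B^5)$ such sites.

Each choice of $(P_i)_{i\in I}$ has probability $(\mu s^j)^{-|I|}$. So the event has probability at most
$$2\sum_{|I|\ge k/2}\Bigl(\frac{2\mu}\Lambda\cdot\frac{s^j\,\mathrm{polylog}}{\mu s^j}\Bigr)^{|I|}.$$
The polylogarithmic factor does not depend on $\Lambda$. For large enough $\Lambda$ the bound is at most $2^{-k}$. ∎

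**Lemma 11.** *Let $j\le4$ and $\theta\ge\kappa^2$, and condition on a safe history that avoids $z$. Suppose that each matching $M$ assigns weights $\omega(M,P)\in[0,2]$ to the directed walks $P$ that consist of $j$ distinct arcs of $M$ and lie within distance 5 of $z$. Let $X(M)$ be the total weight. For each $P$ of positive weight, let $S(M,P)$ be either $P$ or a cycle of $M$ that contains $P$. Assume that:*

*(i) every tail of an arc of $P$ has at least $\theta s$ out-neighbours off $S(M,P)$, and every head has at least $\theta s$ in-neighbours off $S(M,P)$;*

*(ii) $X(M')\ge X(M)-24$ whenever $|M\setminus M'|\le12$;*

*(iii) for every matching $M'$, we have $\sum_P\max\{\omega(M,P):S(M,P)\setminus P\subseteq M'\}\le\mu s^j$, where an empty maximum is zero.*

*Then, with $\mu'=\theta^{-2j}\mu\cdot\mathrm{polylog}$, we have $\mathbb EX\le\mu'+r^{-\omega(1)}$, and $\Pr(X>\mu'+h)$ is negligible.*

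*Proof.* Let $\mathcal U$ be the event that no window within distance 6 of $z$ is crowded. Its complement has negligible probability.

Take $M\in\mathcal U$ and a walk $P$ of positive weight. For each of the $2j$ sites of $P$, choose an adjacent matched site whose vertex is off $S(M,P)$, so that the chosen sites belong to distinct arcs of $M$. There are at least $(\theta s/2)^{2j}$ ways to do this. Delete these $2j$ arcs and the arcs of $P$, and match every site of $P$ to its chosen site.

The resulting matching $M'$ is consistent with the history and contains $S(M,P)\setminus P$. By Lemma 9, $\Pr(M)\le s^j\,\mathrm{polylog}\cdot\Pr(M')$. Given $M'$ and $P$, there are at most $(h+j)^{2j}$ possibilities for $M$, since the old mate of each chosen site is now an adjacent hole.

Summing with the weights $\omega$ and using (ii) and (iii), we get for every $t$,
$$\mathbb E\bigl[X\,\mathbf 1_{\mathcal U}\,\mathbf 1_{X\ge t}\bigr]\le\tfrac12\mu'\Pr(X\ge t-24).$$
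Taking $t=0$ bounds the expectation, since $X\le r^{O(1)}$. For $t>\mu'$ we get $\Pr(X\ge t)\le\frac12\Pr(X\ge t-24)+r^{-\omega(1)}$. Iterating this $\lfloor h/24\rfloor$ times gives the tail bound. ∎

We apply Lemma 11 in three ways. Below, $A$ is either $\{z\}$ or $N(z)$.

*Fixed families.* For a family $\Phi$ of 1-paths or 2-paths, take its indicator as the weight, with $S(M,P)=P$ and $\theta=1/2$. Then $\mu=\mu(\Phi)$. This gives the upper bound in (A2), and bounds the expected number of members in the matching by $\Lambda\mu(\Phi)+r^{-\omega(1)}$.

*Tiny cycles.* Give weight $s^{-0.9}$ to each arc with tail in $A$ that lies on a tiny cycle. Let $S(M,P)$ be that cycle, and let $\theta=1/2$. Given $M'$ and the tail, the head is one of fewer than $s^{0.9}$ preceding vertices, so $\mu=|A|/s$. This gives the last part of (A1). It also shows that a given vertex lies on a tiny cycle with probability at most $s^{-0.09}$.

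*Bad cycles.* Treat the three ranges of length separately, and let $S(M,P)$ be the bad cycle $C$. Let $P$ be the walk along $C$ that starts with a marked arc and has 3, 4 or 1 arcs respectively. Its weight is the number of ends of the marked arc in $A$, divided by the number of marked arcs of $C$. A cycle has total weight at most two, so (ii) holds. We check (iii).

1. A vertex lies on at most $\kappa^{33}s^2$ sparse directed triangles, by Lemma 5(a). So $\mu=O(|A|\kappa^{33}/s)$, with $\theta=1/2$.

2. Let $P=v_0v_1v_2v_3v_4$ and $|C|=\ell$. There are at most $2|A|s$ choices of $v_0v_1$. Then $M'$ and $\ell$ determine $v_4$, and Lemma 5(a) leaves at most $\kappa^{33}s^2$ choices of $v_2v_3$. The weight is at most $4/(\kappa\ell)$. Summing over $\ell$ gives $\mu=O(|A|\kappa^{32}\log s/s)$, with $\theta=1/2$.

3. Given one end of the marked arc, follow $M'$ from it along the rest of the cycle. The other end is among the first $\kappa^{16}s$ vertices that are joined to it by a sparse arc in the closing direction. The weight is $O(1/(\kappa s))$. So $\mu=O(|A|\kappa^{15}/s)$, with $\theta=\kappa^2$.

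In each case $\mu'\le|A|\kappa^{10}/s$. Adding the holes, we get $a_c(N(z))\le6h$ except with negligible probability. For the empty history we also get
$$\mathbb E\,a_c(u)\le2\rho+4\kappa^{10}/s\le3\rho.\tag{9}$$

### 5.3 A local lemma for random matchings

Consider finitely many events, indexed by $i$. Suppose that event $i$ is decided by a deterministic adaptive procedure, which on a matching $M$ queries a nonempty set $Q_i(M)$ of sites. For matchings $M$ and $N$, let $R_i(M,N)$ be the set of sites in those components of $M\cup N$ that meet $Q_i(M)$.

**Lemma 12.** *Let $N$ be a hard-core matching and let $x>0$. Suppose that for every fixed matching $M$ and every site $v$,*
$$\sum_i\mathbb E\Bigl[\mathbf 1\{i\text{ occurs in }N,\ v\in R_i(N,M)\}\,(1+x)^{|R_i(N,M)|}\Bigr]\le x.\tag{10}$$
*Then in some matching none of the events occurs.*

*Proof.* Sample an initial hard-core matching and, for each $i$, an infinite list of hard-core matchings, all independently. While some event occurs in the current matching $M$, take the first such event $i$ and the next matching $N$ on its list. Exchange $M$ and $N$ on $R=R_i(M,N)$. This gives a new current matching $M^*$ and a discarded matching $N^*$.

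The exchange preserves the product of the two probabilities. Also, $N^*$ agrees with $M$ on $R$. So $i$ occurs in $N^*$, and $R=R_i(N^*,M^*)$. In particular, the step can be undone given $i$, $M^*$ and $N^*$.

A step reads and changes the current matching only on its set $R$. Say that one step precedes a later one if their sets intersect. For a given step, take all steps from which it can be reached by a chain of this relation, and sort them by the length of the longest such chain. Let $I_0,I_1,\dots,I_k$ be the sets of events handled at these levels, so that $I_0$ is a singleton. Steps at the same level have disjoint sets $R$. For $t\ge1$, the set of each step at level $t$ meets the set of a step at level $t-1$.

Any two steps for the same event intersect, at its first query. So the selected steps use an initial segment of each list, and different steps of the process give different sequences $(I_0,\dots,I_k)$. If we run only the selected steps, from level $k$ down to level $0$, each finds its event occurring and has the same set $R$ as before.

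Call a sequence *valid* if, when it is run in this way, all its events occur and the sets $R$ have the two intersection properties above. The expected number of steps of the process is at most the sum, over all sequences, of the probability of being valid.

We bound this sum by running the sequences backwards. Since exchanges are injective and preserve probability, we may treat the final matching and all discarded matchings as independent hard-core samples.

Suppose that we have undone some levels and reached a matching $M$. Let $S$ be the union of the sets $R$ in the level last undone. Each event $i$ of the next level must occur in its own sample $N_i$, and the sets $R_i(N_i,M)$ must be disjoint and meet $S$. Assign to each of them its first site in $S$. These sites are distinct. So by (10), the sum over all possible next levels $I$, including the empty one, satisfies
$$\sum_I\mathbb E\Bigl[\mathbf 1\{I\text{ meets these requirements}\}\prod_{i\in I}(1+x)^{|R_i(N_i,M)|}\Bigr]\le(1+x)^{|S|}.$$
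By induction on the number of levels, the probabilities of all continuations from $(M,S)$ sum to at most $(1+x)^{|S|}$.

There are finitely many choices of $I_0$, so the expected number of steps is finite. The process therefore stops, at a matching in which no event occurs. ∎

### 5.4 Proof of Lemma 6

We define events whose absence implies (A1)–(A5), and then verify (10). Each event has a nonempty *core* $W\subseteq V(G)$. It is decided by querying all sites within distance 5 of $W$, and then following the matchings from those vertices for $\lceil L\rceil$ steps in both directions. This takes at most $|W|r^8$ queries.

**Ordinary events.** These have a single vertex as their core, and each vertex is the core of $r^{O(1)}$ of them. Each will have negligible probability, given any safe history that concerns just one colour and avoids the core.

Each possible failure of (A1) or (A2) is an ordinary event. Section 5.2 shows that its probability is negligible.

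The quantities in (A4) are sums over the colours. At most $6rs^2$ of the 2-paths of $D_c$ meet $N(z)$. So by (2), every nonnegative function $a$ satisfies
$$\sum_ua(u)\pi_{c,u}(z)\le12\eta^{-3}\max_pa(N(p)).$$
Thus, when (A1) holds, each colour contributes at most $\log^3r$ to each quantity in (A4). We truncate the contributions at this value, and take as events the failures of the truncated inequalities.

By (9), the displayed inequality and the estimate for tiny cycles, a colour contributes $O(\log^{-20}r)$ in expectation. The history affects only one colour. So Hoeffding's inequality makes the failure probabilities negligible.

Each possible failure of (A5) is also an ordinary event. For $A\subseteq N(v)$, the number of edges of $\bigcup_cM_c$ between $v$ and $A$ has mean at least $(1-\rho)(|A|-2B)/s\ge|A|B/r-1$. Each colour contributes at most two. So even given the history, this number is at least $|A|B/r-b/3$, except with negligible probability. Taking $A=N(v)\setminus Y$ handles the first inequality.

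For the second, apply this at both $u$ and $v$ with $A=N(u)\cap N(v)$, which we may assume is nonempty. It remains to show that at most $b/3$ vertices of $A$ are joined to both $u$ and $v$ in $\bigcup_cM_c$. Expose the colours one at a time, starting with the colour of the history. Each adds at most four such vertices. A later colour can add one only by using one of at most $4B$ specified edges, or one of at most $2s$ specified 2-paths. This has probability at most $\mathrm{polylog}/s$, and Azuma's inequality gives the claim.

**Trapping events.** Take a colour $c$ and sets $U,X\subseteq W$. Require that $W$ is connected when vertices at distance at most 3 are regarded as adjacent, that $|W|\le4B|U|$, and that every vertex has at most $B$ neighbours in $U$. The event, with core $W$, is that $X$ traps $(c,u)$ for all $u\in U$, and no window within distance 2 of $U$ is crowded.

Suppose that (A1) holds and (A3) fails for $\mathcal E$ and $X$. Consider the union of $X$ and the vertices of the trapped members. One of its components $W$, in the sense above, holds more trapped members than elements of $X$. If it holds $t$ trapped members, then $|W|\le2t$, and some colour accounts for at least $t/(2B)$ distinct vertices among them. These are still trapped by $X\cap W$. So a trapping event occurs.

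To bound the probability of a trapping event, let $\Phi$ consist of the paths in $\bigcup_{u\in U}\Phi_{c,u}$ that avoid $\bigcup_{z\in X}N(z)$. A path belongs to at most $B$ of the families $\Phi_{c,u}$. So if the event can occur, (2) gives $\mu(\Phi)\ge\eta^3|U|s/4$. When it occurs, the matching contains at most $|U|s^{0.95}\le\mu(\Phi)/\Lambda$ members of $\Phi$.

By Lemma 10, the probability of the event given any history that avoids $W$ is at most $2^{-\eta^3B^3|W|/16}$. Only $r^{O(t)}$ trapping events have a core of size $t$ that contains a given vertex.

**Verifying (10).** Put $x=r^{-20}$, and fix $M$ and $v$. We explore the random matching $N$ as follows. First trace the component of $v$ in $M\cup N$. Then, from every vertex of this component, follow $N$ for $\lceil L\rceil+1$ steps in both directions, in the colour of $v$. Let $Q$ be the number of queries made.

Given any history, an unrevealed site is a hole with probability at least $1/(1+\sum\lambda_e)\ge r^{-3}$, where the sum is over its arcs. Tracing a component in one direction stops at the first hole, if not before. So the number of new queries needed to trace any component is dominated by the sum of two geometric variables of mean $r^3$. In particular,
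$$\mathbb E\exp(Q/r^5)=O(1).\tag{11}$$

We claim that, except with negligible probability, every history along this exploration is safe. Call the conditional expected number of holes in a window its *load*. Initially all loads are below one. By Lemma 8, a query changes the conditional hole probabilities by at most 4 in total. Every site lies in $2r$ windows, so at most $8rQ$ windows ever reach load 2.

When a window first reaches load 2, its load is at most 6. If $H$ is its number of holes, then at that moment the conditional expectation of $2^H$ is at most $e^6$, by Lemma 8. This conditional expectation is a nonnegative martingale, and by Jensen's inequality it is at least $2^{\text{load}}$. So the load later exceeds $h/10$ with probability at most $e^62^{-h/10}$. Summing over the windows, the probability of ever meeting an unsafe history is at most $8r\,\mathbb EQ\cdot e^62^{-h/10}$. This proves the claim.

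Now let event $i$ have core $W_i$. If $v\in R_i(N,M)$, then the exploration at some point queries a site within distance 11 of $W_i$. Whenever such a query is made, let $\mathcal H_i$ be the history just before the first one, and let $q_i\le Q$ be its length. This history concerns one colour and avoids $W_i$. Let $p_i$ be the probability of event $i$ given $\mathcal H_i$.

Given $\mathcal H_i$, we can find $R_i(N,M)$ by making at most $|W_i|r^8$ queries and tracing as many components. Each query reveals at most two sites. The geometric bound therefore gives
$$\mathbb E\bigl[(1+x)^{2|R_i(N,M)|}\mid\mathcal H_i\bigr]\le e^{4xq_i}2^{|W_i|}.$$
By the Cauchy–Schwarz inequality, the left side of (10) is at most
$$\mathbb E\Bigl[e^{2xQ}\sum_{i:\ \mathcal H_i\text{ is defined}}\bigl(2^{|W_i|}p_i\bigr)^{1/2}\Bigr].\tag{12}$$

Each core in this sum contains one of the $Qr^{O(1)}$ vertices within distance 11 of a query. For each such vertex, the trapping events contribute a negligible amount. The ordinary events contribute a negligible amount if all histories are safe, and $r^{O(1)}$ otherwise.

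By (11), the claim and another application of Cauchy–Schwarz, the expression (12) is negligible. In particular it is less than $x$. So (10) holds, and Lemma 12 provides a typical sequence of matchings. ∎
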